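\documentclass[12pt,a4paper]{amsart}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\MP}{\mathscr M}
\newcommand{\qm}{\operatorname{qm}}
\newcommand{\m}{\mathtt m}
\newcommand{\E}{\mathsf E}
\newcommand{\NN}{\mathsf N}
\newcommand{\dd}{\,\mathrm d}
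\newcommand{\ii}{\mathrm i}
\newcommand{\ve}{\varepsilon}

\title[Compensated compactness without constant rank]{Sums of squares certificates for\\ compensated compactness without constant rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper determines which integrands are weak-$*$ lower semicontinuous along bounded approximate solutions of a homogeneous linear system of partial differential equations with constant coefficients. No rank condition is imposed on the symbol. Lower semicontinuity is shown to be equivalent to a Jensen inequality for exact stationary solutions. In the $L^\infty$ setting, this extends the theorem of Fonseca and M\"uller from systems of constant rank to all systems. The proof rests on a Positivstellensatz for polynomials in the formal Gaussian moments of a field. Up to a small convex perturbation, every lower semicontinuous integrand extends to a moment polynomial whose monotonicity along the heat flow is witnessed by sums of squares. As applications, Tartar's inequality for quadratic forms is extended to all $C^2$ integrands, and separately quasiconvex functions are shown to be lower semicontinuous along nearly block diagonal gradients.
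\end{abstract}

\maketitle

\section{Introduction}

Consider a differential operator $\cA=\sum_{|\alpha|=k}C_\alpha\partial^\alpha$ of order $k\ge1$ with constant real matrix coefficients, acting on fields $\R^n\to\R^d$. Its approximate solutions on an open set $U\subseteq\R^n$ are the sequences satisfying
\begin{equation}\label{e:seq}
v_l\overset{*}{\rightharpoonup}v\ \text{ in }L^\infty(U;\R^d),\qquad (\cA v_l)_l\ \text{ is precompact in }H^{-k}_{\rm loc}(U).
\end{equation}
A continuous function $f:\R^d\to\R$ is \emph{$\cA$-lower semicontinuous} if
\begin{equation}\label{e:lsc}
\liminf_{l\to\infty}\int\phi\, f(v_l)\dd x\ge\int\phi\, f(v)\dd x
\end{equation}
for all such sequences and all $0\le\phi\in C_c^\infty(U)$. Convex functions always have this property. The simplest nonconvex instance is the div-curl lemma: if $n=d=2$ and
\begin{equation}\label{e:diag}
\cA v=(\partial_2v_1,\partial_1v_2),
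\end{equation}
then both $\xi_1\xi_2$ and $-\xi_1\xi_2$ are $\cA$-lower semicontinuous. Identifying all such functions for a given $\cA$ is a basic problem of compensated compactness \cite{Tar}. It underlies existence theory in nonlinear elasticity, bounds in homogenization, and compactness for conservation laws.

The answer is known in two regimes. For quadratic $f$ and arbitrary $\cA$, Tartar \cite{Tar} showed that it is enough to test $f$ on plane waves. For general $f$, the theory assumes that the symbol $\cA(\zeta)=\sum C_\alpha\zeta^\alpha$ has \emph{constant rank} on $\R^n\setminus\{0\}$. Under this assumption Murat \cite{Mur} described the weakly continuous functions. Building on work of Morrey \cite{Mor} and Dacorogna \cite{Dac}, Fonseca and M\"uller \cite{FM} then proved that lower semicontinuity is governed by Jensen's inequality for periodic solutions of $\cA v=0$. Constant rank is what allows one to project approximate solutions onto exact ones, and the required estimate is false without it \cite{GR}.

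The assumption fails for \eqref{e:diag}, for the wave equation, and typically for gradients that stay near a subspace of matrices. Here only particular systems have been treated. M\"uller \cite{Mul} handled \eqref{e:diag}, Lee, M\"uller and M\"uller \cite{LMM} its analog in higher dimensions, and Harris, Kirchheim and Lin \cite{HKL} gradients near triangular $2\times2$ matrices. As far as we know, the general case has remained open.

There are two obstacles. First, periodic solutions may be too few. For $\cA=\partial_1-\sqrt2\,\partial_2$ all $\Z^2$-periodic solutions are constant, yet only convex functions are lower semicontinuous. Second, approximate solutions need not resemble exact ones. Exact solutions of \eqref{e:diag} have product distributions on squares, while approximate solutions produce laminates of every order.

This paper gets around both obstacles with the method of Klep, Magron and Vol\v ci\v c \cite{KMV}. They treat the moments of a measure as independent commuting variables and certify inequalities between them by sums of squares. We apply this to the local moments of a field. The resulting certificate is an algebraic identity, and an identity remains usable when the equation $\cA v=0$ holds only approximately.

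\subsection*{Gaussian moment polynomials}

Let $\gamma$ be the standard Gaussian measure on $\R^n$, and let $H_\beta$ be the Hermite polynomials, normalized by $\int H_\beta^2\dd\gamma=\beta!$. For $\beta\in\N_0^n$ let $z_\beta=(z_{\beta,1},\dots,z_{\beta,d})$ be a vector of variables. At a bounded field $F:\R^n\to\R^d$ it evaluates as the moment
$$z_\beta(F)=\int H_\beta F\dd\gamma.$$
Let $\MP$ be the real polynomial ring in all the $z_{\beta,i}$, and let $I$ be the ideal generated by those with $\beta\ne0$. Translating and dilating $F$ induces the derivations of $\MP$ given by
$$D_jz_\beta=z_{\beta+e_j}\quad(j=1,\dots,n),\qquad Tz_\beta=|\beta|z_\beta+\sum_jz_{\beta+2e_j}.$$
The operator $\cA$ is represented by the vector $a=\sum_\alpha C_\alpha z_\alpha$.

Let $\m_i:\MP[y_1,\dots,y_n]\to\MP$ be the $\MP$-linear map with $\m_i(H_\beta)=z_{\beta,i}$. The constraint that $F$ takes values in $K_R=[-R,R]^d$ is encoded by the quadratic module $\qm_R$, which consists of the finite sums of elements
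$$G^2,\qquad R\int q^2\dd\gamma(y)\pm\m_i(q^2)\qquad(G\in\MP,\ q\in\MP[y]).$$
A polynomial $p$ on $\R^d$ \emph{has a certificate on $K_R$} if there are $B,P_1,\dots,P_n\in\MP$ and $\lambda\ge0$ such that
\begin{equation}\label{e:cert}
B-p(z_0)\in I,\qquad -TB+\sum_jD_jP_j+\lambda|a|^2\in\qm_R.
\end{equation}
Informally, $B$ extends $p$, and its integral decreases along the heat flow up to an error controlled by $\cA F$. Once the variables and degrees are bounded, \eqref{e:cert} is a semidefinite feasibility problem.

\subsection*{Main results}

Let $\R^n$ act on a $\sigma$-finite measure space $(\Omega,\mu)$ by measure preserving maps $\tau_x$. A function $w\in L^2(\Omega;\R^d)$ is a \emph{stationary solution} if it is orthogonal to the invariant functions and almost every realization $x\mapsto w(\tau_x\omega)$ solves $\cA v=0$. Periodic solutions of mean zero ($\Omega=\T^n=\R^n/\Z^n$) and compactly supported solutions ($\Omega=\R^n$) are examples. For $f\in C^2(\R^d)$ write
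$$f_\xi(\eta)=f(\xi+\eta)-f(\xi)-\nabla f(\xi)\cdot\eta.$$

\begin{thmA}[Theorem \ref{t:main}]\label{ta:a}
For every $\cA$ and every $f\in C^2(\R^d)$, the following are equivalent:
\begin{enumerate}[\rm (i)]
\item $f$ is $\cA$-lower semicontinuous;
\item $\int_\Omega f_\xi(w)\dd\mu\ge0$ for all $\xi\in\R^d$ and all bounded stationary solutions $w$.
\end{enumerate}
\end{thmA}

On a probability space, (ii) is Jensen's inequality $\int f(\xi+w)\dd\mu\ge f(\xi)$. A merely continuous $f$ is handled by applying the theorem to its mollifications. If $f$ has polynomial growth, then it suffices to test on probability spaces, provided fields with finite moments of all orders are admitted (Corollary \ref{c:prob}).

The implication (ii)$\Rightarrow$(i) passes through the certificates \eqref{e:cert}. For polynomials they give a purely algebraic characterization.

\begin{thmA}[Corollary \ref{c:poly}]\label{ta:b}
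For every $\cA$ and every polynomial $f$, the following are equivalent:
\begin{enumerate}[\rm (i)]
\item $f$ is $\cA$-lower semicontinuous;
\item $f+\ve|\xi|^2$ has a certificate on $K_R$ for all $R,\ve>0$.
\end{enumerate}
\end{thmA}

The proof of Theorem \ref{ta:b} combines real algebra, analytic vectors and a martingale argument. Integrating a certificate yields a quantitative estimate, which for quadratic forms goes back to Tartar.

\begin{thmA}[Corollary \ref{c:garding}]\label{ta:c}
Let $f\in C^2(\R^d)$ be $\cA$-lower semicontinuous and $R,\ve>0$. There is $\lambda\ge0$ such that every measurable $F:\T^n\to K_R$ with mean $\bar F$ satisfies
$$\int_{\T^n}f(F)\dd x\ge f(\bar F)-\ve\|F-\bar F\|_{L^2}^2-\lambda\|\cA F\|_{\dot H^{-k}}^2.$$
\end{thmA}

Exact solutions are often rigid, which makes condition (ii) of Theorem \ref{ta:a} easy to check. In this way the lower semicontinuity results of \cite{Mul,LMM,HKL}, for bounded sequences, become special cases of one criterion (Corollary \ref{c:flag}). We also obtain a product theorem in which the factors are arbitrary systems.

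\begin{thmA}[Corollary \ref{c:block}]\label{ta:d}
Split $x=(x^1,\dots,x^r)$ and $v=(v^1,\dots,v^r)$ into blocks, and let $\cA_i$ be a first order operator in $x^i$ acting on $v^i$. Let $\cA v$ consist of all $\cA_iv^i$ and all $\nabla_{x^j}v^i$ with $j\neq i$. A continuous function is $\cA$-lower semicontinuous if and only if it is $\cA_i$-lower semicontinuous in the $i$th block, for every $i$ and all values of the other blocks.
\end{thmA}

\section{Preliminaries}

This section collects the facts about stationary solutions and moment polynomials that are needed later. For a symmetric matrix $Q$ write $Q[\eta,\eta']=\eta^{\mathsf T}Q\eta'$ and $Q[\eta]=Q[\eta,\eta]$. If $f\in C^2(\R^d)$ and all arguments range over a fixed bounded set, Taylor's formula gives
\begin{equation}\label{e:taylor}
|f_\xi(\eta)-f_\xi(\eta')|\le C(|\eta|+|\eta'|)|\eta-\eta'|,\qquad |f_\xi(\eta)-f_{\xi'}(\eta)|\le\varpi(|\xi-\xi'|)|\eta|^2,
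\end{equation}
where $\varpi$ is nondecreasing and $\varpi(0+)=0$.

The class of $\cA$-lower semicontinuous functions is closed under locally uniform limits. By Fatou's lemma it is closed under convolution with nonnegative test functions. Hence a continuous function belongs to it if and only if all its mollifications do.

\subsection{Stationary solutions}

All measure spaces are standard and all actions are measurable. Every $w\in L^2(\Omega;\R^d)$ has a \emph{spectral measure} $\sigma_w$. This is the finite measure on $\R^n$, with positive semidefinite hermitian matrix values, such that
$$\int w(\tau_x\omega)w(\omega)^{\mathsf T}\dd\mu(\omega)=\int e^{\ii x\cdot\zeta}\dd\sigma_w(\zeta).$$
By the spectral theorem, $w$ is a stationary solution if and only if
\begin{equation}\label{e:spec}
\sigma_w(\{0\})=0\qquad\text{and}\qquad\cA(\zeta)\dd\sigma_w(\zeta)=0.
\end{equation}
We call $f\in C^2(\R^d)$ \emph{stationarily quasiconvex} if it satisfies (ii) of Theorem \ref{ta:a}.

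\begin{lemma}\label{l:basic}
Let $f$ be stationarily quasiconvex.
\begin{enumerate}[\rm (1)]
\item If $w$ is a bounded stationary solution and $\bar\xi:\Omega\to\R^d$ is bounded and invariant, then $\int f_{\bar\xi}(w)\dd\mu\ge0$.
\item If $\zeta\neq0$ and $\cA(\zeta)\eta=0$, then $\nabla^2f(\xi)[\eta]\ge0$ for all $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The restriction of $w$ to an invariant set is a stationary solution. This settles the case where $\bar\xi$ takes finitely many values. The general case follows by uniform approximation of $\bar\xi$ and \eqref{e:taylor}.

(2) Take $\Omega=\R/2\pi\Z$, $\tau_x\omega=\omega+\zeta\cdot x$ and $w=s\eta\cos\omega$, and let $s\to0$.\end{proof}

\subsection{Evaluations of Gaussian moment polynomials}

Let $X_R$ be the set of measurable fields $\R^n\to K_R$ with the weak-$*$ topology. It is compact and metrizable. The moments separate its points, so $\MP$ is dense in $C(X_R)$. The common zeros of $I$ are the constant fields. For $x\in\R^n$ and $t>0$ put
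$$F^{x,t}(y)=F(x+ty),\qquad F_t(x)=\int F(x+ty)\dd\gamma(y).$$
Then $\partial_tF_t=t\Delta F_t$ and $z_\beta(F^{x,t})=t^{|\beta|}\partial^\beta F_t(x)$. Consequently, for $G\in\MP$,
\begin{equation}\label{e:der}
t\partial_{x_j}G(F^{x,t})=(D_jG)(F^{x,t}),\qquad t\partial_tG(F^{x,t})=(TG)(F^{x,t}),
\end{equation}
and $a(F^{x,t})=t^k\cA F_t(x)$. The derivations $D_j$ and $T$ map $\MP$ into $I$, so they preserve every power of $I$.

For $f\in C^2(\R^d)$ define the function $h_f=\sum_j\nabla^2f(z_0)[z_{e_j}]$ on $X_R$. If $p$ is a polynomial, then
\begin{equation}\label{e:h}
h_p=\sum_jD_j^2p(z_0)-Tp(z_0)\in I^2.
\end{equation}

The next lemma is the counterpart of the archimedean Positivstellensatz of \cite{KMV}, and it is proved in the same way.

\begin{lemma}\label{l:arch}
Elements of $\qm_R$ are nonnegative on $X_R$. Every $G\in\MP$ that is strictly positive on $X_R$ belongs to $\qm_R$.
\end{lemma}

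\begin{proof}
The first assertion is clear. Every $q\in\R[y]$ equals $(q+\frac14)^2-(q-\frac14)^2$, so $N\pm\m_i(q)\in\qm_R$ for some $N>0$. Thus $\qm_R$ is archimedean \cite[Proposition 5.2.3]{Mar}. By the representation theorem \cite[Theorem 5.4.4]{Mar}, it contains every element that is positive under all homomorphisms $\varphi:\MP\to\R$ with $\varphi(\qm_R)\subseteq\R_{\ge0}$. It remains to see that each such $\varphi$ is evaluation at a point of $X_R$.

The symmetric bilinear form $(q,q')\mapsto\varphi(\m_i(qq'))$ on $\R[y]$ has norm at most $R$ with respect to $L^2(\gamma)$. Taking $q'=1$ gives $F_i\in L^2(\gamma)$ with $\varphi(\m_i(q))=\int qF_i\dd\gamma$. Then $\int q^2(R\pm F_i)\dd\gamma\ge0$ for all polynomials $q$. These are dense in $L^4(\gamma)$, so $|F_i|\le R$.
\end{proof}

\subsection{Comparison with existing work}

\subsubsection{Moment polynomials}
From \cite{KMV} we take the ring of formal moments and the quadratic module generated by moments of squares. We also follow the plan of their perturbative Positivstellensatz: pass to a positive functional, use factorial bounds to obtain analytic vectors, and decompose the functional into true evaluations. The new features are the derivations and the fact that \eqref{e:cert} must be an equality at every constant field, so that no positive constant can be added. We therefore work inside $I^2$ with an order unit, an idea from \cite{BSS}. Sums of squares have been used to verify integral inequalities \cite{Fan}, polyconvexity \cite{FHKMW} and rank-one convexity \cite{Gam}.

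\subsubsection{Heat flow methods}
Bruno and Pasqualotto \cite{BP} recently proved quasiconvexity of the Dacorogna--Marcellini energy by showing that $h_p$ is nonnegative up to a divergence. In our terms they use the choice $B=p(z_0)$. For $\cA=\operatorname{curl}$, Theorem \ref{ta:b} shows that their method becomes complete, up to $\ve$ and on bounded sets, once $B$ may depend on higher moments (see Remark \ref{r:cr}). This does not conflict with the nonlocality of quasiconvexity \cite{Kri}, because $B$ depends on $p$ globally. The heat flow is also used in \cite{GeR} to study concentrations, and $B$ may be viewed as a Bellman function in the sense of \cite{NV}.

\subsubsection{Ergodic theory}
Stationary test fields are standard in stochastic homogenization \cite{JKO}. The scale invariant measure in Section \ref{s:psatz} is an infinite relative of Furstenberg's magnification processes \cite{Fur}. Lemma \ref{l:far} uses the mass transport principle \cite{BLPS}, and Corollary \ref{c:prob} uses Poisson suspensions \cite{Roy}.

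\section{Positivstellensatz for Gaussian moment polynomials}\label{s:psatz}

In this section we show that stationary quasiconvexity produces certificates (Theorem \ref{t:psatz}). If a certificate does not exist, there is a separating functional on $I^2$. We split it into an invariant measure on exact solutions and an infinitesimal part that lives at the constant fields, and estimate the two parts separately.

Fix $R>0$. Let $M$ be the set of finite sums of elements $g^2s$ with $g\in I$ and $s\in\qm_R$, and let
$$V=TI^2+\sum_jD_jI^2.$$
Both $M$ and $V$ are contained in $I^2$. For a constant symmetric matrix $Q$ put $\E_l^Q=\sum_{|\beta|=l}Q[z_\beta]/\beta!$, and write $\E_l$ when $Q$ is the identity. Since $\sum_j\sum_{|\beta|=l}Q[z_{\beta+e_j}]/\beta!=(l+1)\E^Q_{l+1}$, the Leibniz rule gives
\begin{equation}\label{e:LP}
\Big(T-\sum_jD_j^2\Big)\E_l^Q=2l\,\E_l^Q-2(l+1)\E_{l+1}^Q.
\end{equation}
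In particular, $l\,\E_l-\E_1\in V$ for all $l\ge1$.

\begin{lemma}\label{l:unit}
For every $G\in I^2$ there is $N>0$ such that $N\E_1\pm G\in M+V$.
\end{lemma}

\begin{proof}
The elements $G$ with this property form a subspace. It contains $z_{\beta,i}^2$ for $\beta\ne0$, because $\beta!\,\E_{|\beta|}-z_{\beta,i}^2\in M$. Let $u,u'$ be variables in $I$ and let $G'\in\MP$. By Lemma \ref{l:arch}, $N-G'^2\in\qm_R$ for large $N$. Then
$$u^2+Nu'^2\pm2uu'G'=(u\pm u'G')^2+u'^2(N-G'^2)\in M.$$
So the subspace contains all the elements $uu'G'$, and these span $I^2$.
\end{proof}

Until Theorem \ref{t:psatz}, let $L:I^2\to\R$ be a linear functional satisfying
\begin{equation}\label{e:L}
L(M)\subseteq\R_{\ge0},\qquad L(V)=0,\qquad L(\E_1)=1,\qquad L(|a|^2)=0.
\end{equation}
Note that $L(\E_l)=1/l$. Let $\Omega$ be the set of nonconstant fields in $X_R$.

\begin{proposition}\label{p:rep}
There are a $\sigma$-finite Borel measure $\mu$ on $\Omega$ with $I\subset L^2(\mu)$ and a linear functional $L_0$ on $I^2$ such that $L(G)=\int G\dd\mu+L_0(G)$ for $G\in I^2$, and:
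\begin{enumerate}[\rm (a)]
\item $\mu$ is invariant under all maps $F\mapsto F^{x,t}$, and $\cA F=0$ for $\mu$-almost every $F$;
\item $L_0$ is nonnegative on $M$, and vanishes on $V$, on $I^3$ and at $|a|^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: construction of $\mu$.}
Let $g\in I$. By Lemma \ref{l:arch}, the functional $G\mapsto L(g^2G)$ on $\MP$ is nonnegative at every $G$ that is positive on $X_R$. Hence it is integration against a finite positive measure $\mu_{g,g}$ on $X_R$. Polarization gives signed measures with $L(gg'G)=\int G\dd\mu_{g,g'}$. Testing against $\MP$ shows that $g''^2\mu_{g,g'}=gg'\mu_{g'',g''}$ for $g,g',g''\in I$.

Countably many open sets $\{g\ne0\}$ cover $\Omega$. The measures $g^{-2}\mu_{g,g}$ on these sets agree on overlaps, so they define a $\sigma$-finite measure $\mu$ with $\mu_{g,g'}=gg'\mu$ on $\Omega$. Let $L_0=L-\int\cdot\dd\mu$. Then $L_0(gg'G)$ is the integral of $G$ against $\mu_{g,g'}$ over the constant fields. Thus $L_0$ is nonnegative on $M$ and vanishes on $I^3$. Moreover, $\int\E_l\dd\mu\le1/l$.

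\emph{Step 2: analyticity.}
For $\varphi\in H^1(\gamma)$ consider the function $\ell_\varphi(F)=\int\varphi F_i\dd\gamma$, where $F_i$ is a fixed component of $F$. Its supremum norm on $X_R$ is at most $R\|\varphi\|_{L^2(\gamma)}$. Suppose $\int\varphi\dd\gamma=0$, and let $\varphi_l$ be the Hermite component of $\varphi$ of degree $l$. Then $|\ell_\varphi|\le\sum_{l\ge1}\|\varphi_l\|\,\E_l^{1/2}$, and therefore
$$\|\ell_\varphi\|_{L^2(\mu)}\le\sum_{l\ge1}l^{-1/2}\|\varphi_l\|\le2\Big(\sum_{l\ge1}l\|\varphi_l\|^2\Big)^{1/2}=2\|\nabla\varphi\|_{L^2(\gamma)}.$$
We have $z_{\beta,i}(F^{x,t})=\ell_\varphi(F)$ with $\varphi=t^{|\beta|}\partial_x^\beta\rho_{x,t}$, where
$$\rho_{x,t}(y)=t^{-n}\exp\Big(\frac{|y|^2}{2}-\frac{|y-x|^2}{2t^2}\Big).$$
This $\varphi$ has mean zero if $\beta\neq0$. As a map into $H^1(\gamma)$, $(x,t)\mapsto\rho_{x,t}$ extends holomorphically to complex $(x,t)$ with $\operatorname{Re}t^{-2}>\frac12$. So on $\R^n\times(0,\sqrt2)$, the function $F\mapsto z_{\beta,i}(F^{x,t})$ depends analytically on $(x,t)$ in $C(X_R)$, and also in $L^2(\mu)$ if $\beta\neq0$. It follows that for $G\in I^2$ the function
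$$\Phi_G(x,t)=\int G(F^{x,t})\dd\mu(F)$$
is real analytic on this domain. By \eqref{e:der}, $t\partial_{x_j}\Phi_G=\Phi_{D_jG}$ and $t\partial_t\Phi_G=\Phi_{TG}$.

\emph{Step 3: invariance.}
Let $G\in I^3$. Every derivative of $\Phi_G$ of positive order at $(0,1)$ equals $\int G'\dd\mu$ for some $G'\in I^3\cap V$. This integral is $L(G')=0$, so $\Phi_G$ is constant.

Let $\mu'$ be the image of $\mu$ under $F\mapsto F^{x,t}$, where $t<\sqrt2$. For $g\in I$ the finite measures $g^4\mu$ and $g^4\mu'$ agree on $\MP$, hence coincide. So $\mu'=\mu$. These maps generate the group of all translations and dilations, which therefore preserves $\mu$. Now $\Phi_G$ is constant for every $G\in I^2$. Differentiating at $(0,1)$ shows that $\int\cdot\dd\mu$ vanishes on $V$, and hence so does $L_0$.

Finally, $\int|a|^2\dd\mu$ and $L_0(|a|^2)$ are nonnegative with sum zero. By invariance, almost every $F$ satisfies $\cA F_t(x)=0$ for a dense set of $(x,t)$, and so $\cA F=0$.
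\end{proof}

The infinitesimal part $L_0$ is a superposition of plane waves. To see this we use Nelson's theorem in the form \cite[Theorem 7.18]{Sch}. It states that symmetric operators which commute on a common invariant dense domain, consisting of analytic vectors for each of them, have strongly commuting self-adjoint closures.

\begin{lemma}\label{l:bdry}
There is a finite measure $\sigma$ on $K_R\times(\R^n\setminus\{0\})$ with positive semidefinite hermitian values such that $\cA(\zeta)\dd\sigma(\xi,\zeta)=0$ and
$$L_0(h_p)=\int\tr\big(\nabla^2p(\xi)\dd\sigma(\xi,\zeta)\big)\qquad\text{for every polynomial }p.$$
\end{lemma}

\begin{proof}
Put $Q=\nabla^2p(z_0)$ and $\eta=\sum_jz_{2e_j}$. Modulo $I^3$, the entries of $Q$ behave as constants when a derivation is applied to an element of $I^2$. So \eqref{e:LP} with $l=1$, followed by two integrations by parts, gives
\begin{equation}\label{e:parts}
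h_p\equiv\sum_{j,j'}Q[z_{e_j+e_{j'}}]\equiv Q[\eta]\pmod{V+I^3}.
\end{equation}

Equip the complexification of $I$ with the semi-inner product $L_0(g\overline{g'})$, and let $\mathcal H$ be the associated Hilbert space. Elements of $I^2$ are null vectors. Multiplication by $z_{0,i}$ is a symmetric operator of norm at most $R$, by Lemma \ref{l:arch}. The operators $-\ii D_j$ are symmetric because $L_0(V)=0$; by the Cauchy--Schwarz inequality they preserve null vectors. All these operators commute modulo $I^2$.

Modulo $I^2$, the domain is spanned by the vectors $q(z_0)z_{\beta,i}$ with $\beta\ne0$, and $D_j^s$ maps such a vector to $q(z_0)z_{\beta+se_j,i}$. Since $L_0(z_{\beta,i}^2)\le\beta!\,L(\E_{|\beta|})\le\beta!$, these vectors are analytic. Nelson's theorem gives a joint spectral resolution $\mathsf P$ of $z_0$ and $-\ii D$ on $K_R\times\R^n$. Let $\sigma_{ii'}=\langle\mathsf P(\cdot)\eta_i,\eta_{i'}\rangle$. Then \eqref{e:parts} yields the formula for $L_0(h_p)$.

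Each $\eta_i=\sum_jD_jz_{e_j,i}$ lies in the sum of the ranges of the $D_j$, so $\sigma$ has no mass on $\{\zeta=0\}$. The entries of $a$ are null vectors, and hence so are those of $\sum_\alpha C_\alpha D^\alpha\eta=\sum_jD_j^2a$. Therefore $\cA(\zeta)\dd\sigma=0$.
\end{proof}

We turn to $\mu$. Stationary quasiconvexity concerns oscillations around a fixed value, so we need to know that almost every field has such a value. This is not automatic, because $\mu$ may be infinite.

\begin{lemma}\label{l:far}
The limit $\bar\xi(F)=\lim_{t\to\infty}F_t(0)$ exists for $\mu$-almost every $F$. It is invariant under the maps $F\mapsto F^{x,t}$.
\end{lemma}

\begin{proof}
Invariance follows from the bound $|\nabla F_t|\le C/t$, valid on $X_R$. For existence, fix a component of $F$ and denote it again by $F$. Let $W$ be a standard Brownian motion in $\R^n$ with law $\mathbb P$, let $\mathbb Q=\mu\times\mathbb P$, and put
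$$Y_s=F_{\sqrt s}(W_s),\qquad s>0.$$
Fix $b<b'$. A \emph{passage} is an interval $[s,s']$ with $Y_s=b$, $Y_{s'}=b'$ and $b<Y<b'$ in between.

\emph{Step 1: counting passages.}
Fix $s_0>1$. Put $\widetilde F=F(W_{s_0}+\cdot)$ and $\widetilde W_u=W_{s_0-u}-W_{s_0}$ for $0\le u\le s_0$. By translation invariance of $\mu$ and Fubini's theorem, the distribution of $(\widetilde F,\widetilde W)$ is the product of $\mu$ and Wiener measure. For fixed $\widetilde F$, the process
$$Y_{s_0-u}=\widetilde F_{\sqrt{s_0-u}}(\widetilde W_u),\qquad 0\le u<s_0,$$
is a bounded continuous martingale. Hence $Y_s$ converges as $s\to0$, $\mathbb Q$-almost everywhere.

Stop this martingale at its alternate visits to $b'$ and $b$, and at time $s_0-1$. The increments are orthogonal, and each passage inside $[1,s_0]$ contributes an increment of size $b'-b$. Also $\int|\nabla F_t(x)|^2\dd\mu\le t^{-2}\int\E_1\dd\mu\le t^{-2}$. So the It\^o isometry gives
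\begin{equation}\label{e:pass}
(b'-b)^2\int\#\{\text{passages inside }[1,s_0]\}\dd\mathbb Q\le\int_1^{s_0}\frac{\mathrm ds}{s}=\log s_0.
\end{equation}

The bijection $\theta:(F,W)\mapsto(F^{0,2},\frac12W_{4\,\cdot})$ preserves $\mathbb Q$, and $Y_s\circ\theta=Y_{4s}$. Let $N_r$ be the number of passages that start in $[1,4)$ and end before $4^r$. The passages counted by $N_r\circ\theta^j$ for $j=0,\dots,r-1$ are distinct and lie inside $[1,4^{2r}]$. By \eqref{e:pass}, $\int N_r\dd\mathbb Q\le2(b'-b)^{-2}\log4$. Letting $r\to\infty$, we see that the number of passages starting in $[1,4)$ is $\mathbb Q$-integrable.

\emph{Step 2: mass transport.}
Since $Y$ is continuous and converges at $0$, the passages can be numbered from the left. Let $Z$ be the set where there are infinitely many of them. Let $Z_j\subseteq Z$ be the set where the $j$th passage starts in $[1,4)$. Each $Z_j$ is a fundamental domain for the action of $\theta$ on $Z$, so all the $Z_j$ have the same measure. By Step 1, $\sum_j\mathbb Q(Z_j)<\infty$. Hence $\mathbb Q(Z_1)=0$, and so $\mathbb Q(Z)=0$.

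Letting $b,b'$ range over the rationals, we conclude that $Y_s$ converges as $s\to\infty$, $\mathbb Q$-almost everywhere. Fix an $F$ for which this holds $\mathbb P$-almost surely. Since $|\nabla F_t|\le C/t$, the limit depends only on the increments of $W$ after any given time. It is thus almost surely constant, by Kolmogorov's zero-one law. By dominated convergence, $F_{\sqrt{2s}}(0)=\int Y_s\dd\mathbb P$ tends to this constant.
\end{proof}

\begin{lemma}\label{l:bulk}
If $f$ is stationarily quasiconvex, then $\int h_f\dd\mu\ge0$.
\end{lemma}

\begin{proof}
Let $\R^n$ act on $(\Omega,\mu)$ by translations. We regard $F_t(0)$ and its spatial derivatives as functions on $\Omega$, and omit the argument $0$. All derivatives of positive order lie in $L^2\cap L^\infty$. For $1\le s\le r$ the function
$$F_s-F_r=-\int_s^rt\,\Delta F_t\dd t$$
is bounded and square integrable, and its realizations solve $\cA v=0$. It is the divergence of an $L^2$ function, hence orthogonal to the invariant functions. So it is a stationary solution, and Lemmas \ref{l:basic}(1) and \ref{l:far} give
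$$0\le\int f_{\bar\xi}(F_1-F_r)\dd\mu=-\int_1^r\int\nabla f_{\bar\xi}(F_s-F_r)\cdot s\,\Delta F_s\dd\mu\dd s.$$
The function $\nabla f_{\bar\xi}(F_s-F_r)$ and its spatial derivatives of first order are in $L^2(\mu)$. By translation invariance of $\mu$ and $\bar\xi$, we may integrate by parts. After that we replace $F$ by $F^{0,s}$, using dilation invariance. The result is
$$0\le\int_1^r\Theta(r/s)\frac{\mathrm ds}{s}=\int_1^r\Theta(t)\frac{\mathrm dt}{t},$$
where
$$\Theta(t)=\sum_j\int\nabla^2f(\bar\xi+F_1-F_t)\big[\partial_jF_1-\partial_jF_t,\ \partial_jF_1\big]\dd\mu.$$
The function $\Theta$ is bounded on $[1,\infty)$. As $t\to\infty$ we have $\|\partial_jF_t\|_{L^2(\mu)}\le1/t\to0$, and $\bar\xi-F_t\to0$ boundedly almost everywhere. Therefore $\Theta(t)\to\int h_f\dd\mu$. Divide the inequality by $\log r$ and let $r\to\infty$.
\end{proof}

\begin{theorem}[Positivstellensatz]\label{t:psatz}
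Let $f\in C^2(\R^d)$ be stationarily quasiconvex and $R>0$. If $p$ is a polynomial and $\nabla^2p-\nabla^2f$ is positive definite on $K_R$, then $p$ has a certificate on $K_R$.
\end{theorem}

\begin{proof}
Consider the convex cone $\mathcal C=M+V-\R_{\ge0}|a|^2$ in $I^2$. Suppose $h_p\notin\mathcal C$. By Lemma \ref{l:unit}, $\E_1$ is an algebraic interior point of $\mathcal C$. The Hahn--Banach separation theorem gives a nonzero linear functional $L$ that is nonnegative on $\mathcal C$ and satisfies $L(h_p)\le0$. Lemma \ref{l:unit} forces $L(\E_1)>0$, and we normalize $L(\E_1)=1$. Since $\pm|a|^2\in\mathcal C$, the functional $L$ satisfies \eqref{e:L}.

Choose $c>0$ with $\nabla^2p\succeq\nabla^2f+c\operatorname{Id}$ on $K_R$. By Lemma \ref{l:bulk},
$$\int h_p\dd\mu\ge c\int\E_1\dd\mu.$$
The density of the measure $\sigma$ of Lemma \ref{l:bdry} with respect to $\tr\sigma$ has range in the complexification of $\ker\cA(\zeta)$. So $\int\tr(\nabla^2f\dd\sigma)\ge0$ by Lemma \ref{l:basic}(2). Applying Lemma \ref{l:bdry} to $p$ and to $\frac12|\xi|^2$, we get $L_0(h_p)\ge c\,L_0(\E_1)$. Adding the two estimates gives $L(h_p)\ge c$, a contradiction.

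Thus $h_p=s+TB'+\sum_jD_jP_j'-\lambda|a|^2$ with $s\in M$, $B',P'_j\in I^2$ and $\lambda\ge0$. By \eqref{e:h}, the elements $B=p(z_0)+B'$ and $P_j=D_jp(z_0)-P_j'$ satisfy \eqref{e:cert}.
\end{proof}

\section{Lower semicontinuity for arbitrary systems}

This section proves Theorems \ref{ta:a} and \ref{ta:b}. We first integrate a certificate along the heat flow, and then show that stationary quasiconvexity is necessary.

\begin{proposition}\label{p:sound}
If a polynomial $p$ has a certificate on $K_R$, then \eqref{e:lsc} holds for $p$ and every sequence \eqref{e:seq} with values in $K_R$.
\end{proposition}

\begin{proof}
Multiply $v_l$ and $v$ by a cutoff $\chi\in C_c^\infty(U;[0,1])$ that equals $1$ on the support of $\phi$. The commutator $[\cA,\chi]$ has order $k-1$. By Rellich's theorem we may thus assume that $v_l,v\in X_R\cap L^2(\R^n)$ and $\cA v_l\to\cA v$ in $H^{-k}(\R^n)$.

For $F\in X_R\cap L^2(\R^n)$ and $0<t\le1$ put
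$$\Phi_F(t)=\int\phi(x)B(F^{x,t})\dd x,\qquad J_F(t)=\int_0^t\|s^k\cA F_s\|_{L^2}^2\frac{\mathrm ds}{s}.$$
At every Lebesgue point $x$ of $F$, the fields $F^{x,t}$ converge weak-$*$ to the constant $F(x)$ as $t\to0$. Since $B-p(z_0)\in I$, it follows that $\Phi_F(0+)=\int\phi\,p(F)\dd x$. By \eqref{e:cert} and \eqref{e:der},
$$-t\Phi_F'(t)\ge t\sum_j\int\partial_j\phi\;P_j(F^{x,t})\dd x-\lambda\int\phi\,|t^k\cA F_t|^2\dd x.$$
The $P_j$ are bounded on $X_R$. Integrating against $\mathrm dt/t$ gives
\begin{equation}\label{e:loc}
\int\phi\,p(F)\dd x\ge\Phi_F(t)-Ct-\lambda\|\phi\|_\infty J_F(t),
\end{equation}
with $C$ independent of $F$ and $t$.

We have $\int_0^1s^{2k-1}e^{-s^2|\zeta|^2}\mathrm ds\le C(1+|\zeta|^2)^{-k}$. By Plancherel's theorem, $J_F(t)^{1/2}$ is a continuous seminorm of $\cA F\in H^{-k}$, and $J_F(0+)=0$. Apply \eqref{e:loc} to $F=v_l$. For fixed $t$ we have $J_{v_l}(t)\to J_v(t)$. Also $\Phi_{v_l}(t)\to\Phi_v(t)$, because $B$ is weak-$*$ continuous and bounded. Hence
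$$\liminf_l\int\phi\,p(v_l)\dd x\ge\Phi_v(t)-Ct-\lambda\|\phi\|_\infty J_v(t).$$
Now let $t\to0$.
\end{proof}

For the converse, let $m(\zeta)=\cA(\zeta)/|\zeta|^k$. For a field $S$ on $\T^n$ let $\|S\|$ be its $L^2$ norm, and put
$$\NN(S)^2=|\widehat S(0)|^2+\sum_{\kappa\in2\pi\Z^n\setminus\{0\}}|m(\kappa)\widehat S(\kappa)|^2.$$
We use the following intermediate property of $f\in C^2(\R^d)$:
\begin{equation}\label{e:P}
\liminf_l\int_{\T^n}f_\xi(S_l)\dd x\ge0\quad\text{whenever }\xi\in\R^d,\ \sup_l\|S_l\|_\infty<\infty,\ \NN(S_l)\to0.
\end{equation}

\begin{proposition}\label{p:nec}
If $f\in C^2(\R^d)$ is $\cA$-lower semicontinuous, then it satisfies \eqref{e:P}. If it satisfies \eqref{e:P}, then it is stationarily quasiconvex.
\end{proposition}

\begin{proof}
For the first assertion, apply \eqref{e:lsc} to $v_l(x)=\xi+S_l(lx)$. This sequence converges weak-$*$ to $\xi$, and $\|\cA v_l\|_{H^{-k}(\T^n)}\le\NN(S_l)$.

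Now assume \eqref{e:P}, and suppose $\int f_\xi(w)\dd\mu<0$ for a bounded stationary solution $w$. Choose $c>0$ with $\int(f_\xi(w)+2c|w|^2)\dd\mu<0$, and let $R=2\|w\|_\infty$. By \eqref{e:taylor} there is $\delta\in(0,1)$ such that
\begin{equation}\label{e:delta}
f_{\xi'}(\eta)\le f_\xi(\eta)+c|\eta|^2\qquad\text{for }|\xi'-\xi|\le\delta,\ |\eta|\le R.
\end{equation}
On the set of periodic fields with $|S|\le R+1$ consider
$$\cE(S)=\int_{\T^n}f_\xi(S)\dd x+c\|S\|^2+\lambda\NN(S)^2.$$
For large $\lambda$, the inequality $\cE(S)\le0$ implies $\|S\|^2\le\delta^2/2$. Otherwise there would be fields with $\NN(S_l)\to0$ and $\int f_\xi(S_l)\le-c\delta^2/2$, contrary to \eqref{e:P}. Fix such a $\lambda$.

\emph{Step 1: a periodic pattern.}
Let $w_\omega^l$ be the periodic field that equals $w(\tau_{lx}\omega)$ for $x\in[0,1)^n$. Its Fourier coefficients satisfy
$$\int\widehat{w_\omega^l}(\kappa)\,\widehat{w_\omega^l}(\kappa)^*\dd\mu(\omega)=\int\Gamma(l\zeta-\kappa)\dd\sigma_w(\zeta),\qquad\Gamma(\zeta)=\Big|\int_{[0,1]^n}e^{\ii x\cdot\zeta}\dd x\Big|^2.$$
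For fixed $\zeta\ne0$ the weights $\Gamma(l\zeta-\kappa)$ sum to $1$ over $\kappa$. As $l\to\infty$ they concentrate on the set $|\kappa-l\zeta|\le\sqrt l$, where $\kappa\neq0$ and $m(\kappa)\to m(\zeta)$. So \eqref{e:spec} and dominated convergence give $\int\NN(w_\omega^l)^2\dd\mu\to0$. In particular, the means of $w_\omega^l$ tend to $0$ in $L^2(\mu)$.

Let $\psi$ be $w_\omega^l$ minus its mean, and consider the quantity
\begin{equation}\label{e:psi}
\int_{\T^n}f_\xi(\psi)\dd x+2c\|\psi\|^2+\lambda\NN(\psi)^2.
\end{equation}
By \eqref{e:taylor}, its integral over $\omega$ tends to $\int(f_\xi(w)+2c|w|^2)\dd\mu<0$. So it is negative for some $l$ and $\omega$. Passing to a Fej\'er mean, we obtain a trigonometric polynomial $\psi$ of mean zero with $|\psi|\le R$ for which \eqref{e:psi} equals $-\vartheta<0$.

\emph{Step 2: inserting the pattern.}
We have $-\infty<\inf\cE\le0$. Choose $S$ with $\cE(S)\le0$ and $\cE(S)<\inf\cE+\vartheta/2$. The set $Z=\{|S|\le\delta\}$ has measure $|Z|\ge\frac12$ by Chebyshev's inequality. Put $S_l=S+1_Z\psi(l\,\cdot)$, so that $|S_l|\le R+1$.

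If $g$ is a scalar trigonometric polynomial, then $\NN(g\psi(l\,\cdot))\to\|g\|\,\NN(\psi)$, because $m(l\kappa+\kappa')\to m(\kappa)$ for $\kappa\ne0$. By approximation in $L^2$, this also holds for $g=1_Z$. Moreover, $1_Z\psi(l\,\cdot)$ tends weakly to $0$. Therefore
$$\lim_l\cE(S_l)=\cE(S)+\int_Z\int_{\T^n}f_{\xi+S(x)}(\psi(y))\dd y\dd x+|Z|\big(c\|\psi\|^2+\lambda\NN(\psi)^2\big).$$
By \eqref{e:delta}, the right-hand side is at most $\cE(S)-|Z|\vartheta<\inf\cE$, a contradiction.
\end{proof}

\begin{theorem}\label{t:main}
A function $f\in C^2(\R^d)$ is $\cA$-lower semicontinuous if and only if it is stationarily quasiconvex.
\end{theorem}

\begin{proof}
Necessity is Proposition \ref{p:nec}. Let $f$ be stationarily quasiconvex, and let a sequence \eqref{e:seq} take values in $K_R$. Given $\ve>0$, approximate $f+\ve|\xi|^2$ in $C^2(K_R)$ by a polynomial $p$, so closely that $\nabla^2p-\nabla^2f$ is positive definite on $K_R$. By Theorem \ref{t:psatz} and Proposition \ref{p:sound}, \eqref{e:lsc} holds for $p$. As $\ve\to0$, such polynomials can be chosen to converge to $f$ uniformly on $K_R$. Hence \eqref{e:lsc} holds for $f$.
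\end{proof}

\begin{corollary}\label{c:poly}
A polynomial $f$ is $\cA$-lower semicontinuous if and only if $f+\ve|\xi|^2$ has a certificate on $K_R$ for all $R,\ve>0$.
\end{corollary}

\begin{proof}
Necessity follows from Theorems \ref{t:main} and \ref{t:psatz}. For sufficiency, apply Proposition \ref{p:sound} and let $\ve\to0$.
\end{proof}

Under a growth condition, infinite measure spaces can be traded for unbounded fields.

\begin{corollary}\label{c:prob}
Let $f$ be continuous and of polynomial growth. Suppose $\int f(\xi+w)\dd\mu\ge f(\xi)$ for all $\xi\in\R^d$ and all stationary solutions $w\in\bigcap_{q<\infty}L^q$ on probability spaces. Then $f$ is $\cA$-lower semicontinuous.
\end{corollary}

\begin{proof}
The hypothesis passes to mollifications, so we may assume that $f$ is smooth with derivatives of polynomial growth. Let $w$ be a bounded stationary solution on a $\sigma$-finite space $(\Omega,\mu)$. Take a Poisson process on $[0,\infty)\times\Omega$ with intensity $\mathrm ds\times\mu$, and let $G_s$ be the compensated integral of $w$ over $[0,s]\times\Omega$.

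The action on $\Omega$ induces a probability preserving action on the Poisson process, and $G_s$ has spectral measure $s\sigma_w$. So $G_s$ is a stationary solution by \eqref{e:spec}. The process $(G_s)_s$ is a L\'evy martingale with bounded jumps, so it has moments of all orders. By Dynkin's formula,
$$0\le\mathbb Ef(\xi+G_s)-f(\xi)=\int_0^s\mathbb E\int f_{\xi+G_u}(w)\dd\mu\dd u.$$
Dividing by $s$ and letting $s\to0$ gives $\int f_\xi(w)\dd\mu\ge0$. Now apply Theorem \ref{t:main}.
\end{proof}

\begin{remark}\label{r:cr}
Suppose $\cA$ has constant rank, and $f\in C^2$ has a gradient of polynomial growth. Then stationary quasiconvexity agrees with the periodic notion of \cite{FM}. One direction is trivial. For the other, let $\Pi$ be the orthogonal projection onto the periodic solutions of mean zero. Constant rank gives $\|S-\Pi S\|\le C\NN(S)$, and by Mikhlin's theorem $\Pi$ is bounded on $L^q$ for $1<q<\infty$. So $\int f_\xi(S_l)-\int f_\xi(\Pi S_l)\to0$ in the situation of \eqref{e:P}. The periodic Jensen inequality thus implies \eqref{e:P}, and Proposition \ref{p:nec} applies. In particular, for $\cA=\operatorname{curl}$, Corollary \ref{c:poly} characterizes the polynomials that are quasiconvex in the sense of Morrey.
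\end{remark}

\begin{example}
For the system \eqref{e:diag} we have $a=(z_{e_2,1},z_{e_1,2})$. If $p=\xi_1\xi_2+\frac\ve2|\xi|^2$, then
$$h_p+\frac1\ve|a|^2=\frac1\ve(\ve z_{e_1,1}+z_{e_1,2})^2+\frac1\ve(\ve z_{e_2,2}+z_{e_2,1})^2+\ve|a|^2.$$
By \eqref{e:h}, this is a certificate with $B=p(z_0)$ and $P_j=D_jB$.
\end{example}

\section{Applications}

We derive a quantitative form of Theorem \ref{t:main}, and then treat two families of systems whose exact solutions can be analyzed directly.

\subsection{A G\aa rding inequality}

For periodic $F$ let $\|\cA F\|_{\dot H^{-k}}=\NN(F-\bar F)$, where $\bar F$ is the mean of $F$.

\begin{corollary}\label{c:garding}
Let $f\in C^2(\R^d)$ be $\cA$-lower semicontinuous and $R,\ve>0$. There is $\lambda\ge0$ such that every measurable $F:\T^n\to K_R$ satisfies
$$\int_{\T^n}f(F)\dd x\ge f(\bar F)-\ve\|F-\bar F\|^2-\lambda\|\cA F\|_{\dot H^{-k}}^2.$$
\end{corollary}

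\begin{proof}
Choose a polynomial $p$ with $0\prec\nabla^2(p-f)\preceq2\ve\operatorname{Id}$ on $K_R$. By Theorems \ref{t:main} and \ref{t:psatz} it has a certificate \eqref{e:cert}. The function $\Phi(t)=\int_{\T^n}B(F^{x,t})\dd x$ satisfies $\Phi(0+)=\int p(F)$ and $\Phi(\infty)=p(\bar F)$. Moreover, $-t\Phi'(t)\ge-\lambda\|t^k\cA F_t\|^2$. Integrating against $\mathrm dt/t$ and using Parseval's identity gives
$$\int p(F)\dd x-p(\bar F)\ge-\lambda\Big(\int_0^\infty t^{2k-1}e^{-t^2}\dd t\Big)\|\cA F\|_{\dot H^{-k}}^2.$$
Finally, $\int(p-f)(F)\dd x-(p-f)(\bar F)\le\ve\|F-\bar F\|^2$ by Taylor's formula.
\end{proof}

\v Sver\'ak \cite{Sve} extended a rank-one convex function from a subspace of matrices by penalizing the distance to that subspace. On bounded sets, the same device works for quasiconvexity, and for every subspace.

\begin{corollary}\label{c:ext}
Let $\pi$ be the orthogonal projection onto a subspace $\mathcal L\subseteq\R^{N\times n}$. Let $f\in C^2(\mathcal L)$ be stationarily quasiconvex for the operator $\operatorname{curl}$ acting on $\mathcal L$-valued fields. For all $R,\ve>0$ there is $\lambda$ such that
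$$g(\xi)=f(\pi\xi)+\ve|\xi|^2+\lambda|\xi-\pi\xi|^2$$
satisfies $\int_{\T^n}g(F)\dd x\ge g(\bar F)$ for all periodic curl-free fields $F$ with $|F|\le R$.
\end{corollary}

\begin{proof}
We have $\operatorname{curl}\pi F=-\operatorname{curl}(F-\pi F)$. So $\|\operatorname{curl}\pi F\|_{\dot H^{-1}}^2$ is at most a constant times the variance of $F-\pi F$. Apply Corollary \ref{c:garding} to $\pi F$.
\end{proof}

\subsection{Flags and blocks}

Both results below use the following identity. If $w=w_1+\dots+w_r$ and $u_i=w_1+\dots+w_i$, with $u_0=0$, then
\begin{equation}\label{e:tele}
f_\xi(w)=\sum_if_{\xi+u_{i-1}}(w_i)+\sum_i\big(\nabla f(\xi+u_{i-1})-\nabla f(\xi)\big)\cdot w_i.
\end{equation}

\begin{corollary}\label{c:flag}
Let $\{0\}=E_0\subset E_1\subset\dots\subset E_r=\R^n$ be subspaces, and let $\Lambda_i$ be the span of the kernels of $\cA(\zeta)$ for $\zeta\in E_i\setminus E_{i-1}$. If a continuous function $f$ is convex on every translate of every $\Lambda_i$, then it is $\cA$-lower semicontinuous.
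\end{corollary}

\begin{proof}
By mollification we may assume $f\in C^2$. Let $w$ be a bounded stationary solution, and let $u_i$ be its orthogonal projection onto the functions invariant under $E_i^\perp$. Then $u_0=0$ and $u_r=w$, and each $u_i$ is bounded by the mean ergodic theorem. The spectral measure of $w_i=u_i-u_{i-1}$ is the restriction of $\sigma_w$ to $E_i\setminus E_{i-1}$. So $w_i$ takes values in $\Lambda_i$ by \eqref{e:spec}, and the first sum in \eqref{e:tele} is nonnegative. The function $\nabla f(\xi+u_{i-1})-\nabla f(\xi)$ lies in $L^2$ and is invariant under $E_{i-1}^\perp$, hence orthogonal to $w_i$. Thus $\int f_\xi(w)\dd\mu\ge0$, and Theorem \ref{t:main} applies.
\end{proof}

\begin{example}
Let $d=n$, and let $\cA v$ consist of all $\partial_jv_i$ with $j\ne i$. For the coordinate flag we get $\Lambda_i=\R e_i$. So separately convex functions are lower semicontinuous, as in \cite{Mul,LMM}.

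Gradients near triangular $2\times2$ matrices lead to $\cA v=(\partial_2v_1,\ \partial_2v_2-\partial_1v_3)$. With $E_1=\R e_1$ we get $\Lambda_1=\{v_3=0\}$ and $\Lambda_2=\{v_1=0\}$. Both planes consist of matrices of rank at most one. So rank-one convexity suffices, as in \cite{HKL}.
\end{example}

\begin{corollary}\label{c:block}
Let $\cA$ be built from $\cA_1,\dots,\cA_r$ as in Theorem \ref{ta:d}. A continuous function $f$ is $\cA$-lower semicontinuous if and only if it is $\cA_i$-lower semicontinuous in the $i$th block, for every $i$ and all values of the other blocks.
\end{corollary}

\begin{proof}
For necessity, take sequences whose $i$th block depends only on $x^i$ and whose other blocks are constant.

For sufficiency we may again assume $f\in C^2$. Let $w$ be a bounded stationary solution of $\cA$, and let $w_i$ be its $i$th block, extended by zeros. Then $w_i$ is invariant under translations in $x^j$ for $j\neq i$. By \eqref{e:spec}, it is a stationary solution of $\cA_i$ for the action of the translations in $x^i$. The function $u_{i-1}$ is invariant under this action. So the second sum in \eqref{e:tele} has integral zero.

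By Theorem \ref{t:main} for $\cA_i$, we have $\int_Zf_{\xi'}(w_i)\dd\mu\ge0$ for every $\xi'\in\R^d$ and every set $Z$ invariant under translations in $x^i$. As in Lemma \ref{l:basic}(1), this gives $\int f_{\xi+u_{i-1}}(w_i)\dd\mu\ge0$. Hence $f$ is stationarily quasiconvex, and Theorem \ref{t:main} applies.
\end{proof}

\begin{example}
Let $(\nabla y_l)_l$ be gradients of block matrix form that converge weak-$*$ in $L^\infty$, and suppose that the off-diagonal blocks converge in $L^2$. The diagonal blocks then satisfy \eqref{e:seq} for the system of Theorem \ref{ta:d} with $\cA_i=\operatorname{curl}$. Let $f$ be a continuous function of the diagonal blocks that has polynomial growth and is quasiconvex in each block separately. By Remark \ref{r:cr} and Corollary \ref{c:block}, $f$ is lower semicontinuous along this sequence. For $1\times1$ blocks this is the case treated in \cite{Mul,LMM}.
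\end{example}

\begin{remark}
Some questions are not answered here. All results concern bounded sequences, whereas \cite{FM} also covers weak convergence in $L^p$ under constant rank. We do not know whether almost periodic solutions suffice in Theorem \ref{t:main}. We do not decide whether Tartar's necessary conditions for weak continuity \cite{Tar} are sufficient for every $\cA$. Lastly, the proof of Theorem \ref{t:psatz} gives no bound on the size of a certificate.
\end{remark}

\end{document}
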